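\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\jump}{\mathrm{jump}}

\title{Superpolynomial Hardness of Fisher Markets\\ with Earning and Utility Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear Fisher markets in which sellers have earning limits and buyers have utility limits. If only one kind of limit is present, an equilibrium can be found in polynomial time. For markets with both, Garg, Hoefer and Mehlhorn \cite{GHM} gave an FPTAS and placed the exact problem in $\mathsf{PPAD}\cap\mathsf{PLS}$, and the existence of a polynomial time algorithm has remained open. We show that there is no such algorithm, assuming the randomized Exponential Time Hypothesis, indistinguishability obfuscation and one-way permutations. This also holds for finding $\varepsilon$-equilibria in time polynomial in $\log(1/\varepsilon)$. The underlying reduction is unconditional. It shows that a polynomial time algorithm would solve Unique End of Potential Line, for instances of size $s$ with $m$-bit potentials, in time $2^{O(\sqrt m)}s^{O(1)}$.

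One of our tools is a universality theorem for parametric minimum-cost flows: after adding a known parabola, every function computed by a Boolean circuit becomes the optimal value function of a network of polynomial size.
\end{abstract}

\section{Introduction}
The {\sl linear Fisher market} is a basic model of equilibrium computation, in which buyers with fixed budgets and linear utilities compete for divisible goods. Its equilibria are the optimal solutions of the Eisenberg--Gale convex program \cite{EG}, and flow techniques find them in polynomial \cite{DPSV} and even strongly polynomial time \cite{Orlin}.

This paper is about two forms of satiation in this model. A seller with an {\sl earning limit} stops selling once he has earned a given amount. A buyer with a {\sl utility limit} stops buying once she has reached a given utility, and keeps the rest of her money. Earning limits are the basis of the approximation algorithm of Cole and Gkatzelis \cite{CG} for Nash social welfare, and utility limits describe budget-additive valuations. Each of the two extensions has a convex programming formulation and a polynomial time algorithm \cite{Cole17,BGHM16,BGHM17}.

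Cole et al.\ \cite{Cole17} asked for a convex program for markets with both kinds of limits. Garg, Hoefer and Mehlhorn \cite{GHM} showed that the set of equilibria can be nonconvex. Under a natural condition called {\sl money clearing}, they proved that an equilibrium exists, and gave an FPTAS as well as an exact polynomial time algorithm for a constant number of buyers or goods. They also proved that the exact problem belongs to $\mathsf{PPAD}\cap\mathsf{PLS}$, and singled it out as the first market equilibrium problem in this class for which no polynomial time algorithm was known. To our knowledge, neither such an algorithm nor any hardness result has been given since.

We answer this question in the negative, under assumptions that are standard in complexity theory and cryptography. Some assumption is needed, since an unconditional lower bound would imply $\mathsf{P}\ne\mathsf{NP}$. In our markets every buyer values at most two goods. The lower bound also shows that the dependence of the FPTAS on $1/\varepsilon$ cannot be made polylogarithmic, and that the problem is not fixed-parameter tractable in the number of buyers who can reach their limits.

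The closest earlier results are very recent. Kroer, Mehta and Nan \cite{KMN} and Liu et al.\ \cite{LMTYZ} proved that linear Fisher markets with {\sl chores} are complete for $\mathsf{CLS}=\mathsf{PPAD}\cap\mathsf{PLS}$. Batziou, Fearnley, Hollender and Savani \cite{BFHS} proved conditional superpolynomial lower bounds for Tarski fixed points. Our reduction is subexponential like that of \cite{BFHS} and starts from the same kind of problem, but a market cannot implement the general monotone circuits available there.

Section~\ref{sec:def} defines the problems and states the results. Section~\ref{sec:app} derives the lower bounds from the reduction. Section~\ref{sec:background} describes the earlier techniques and outlines ours. The reduction is proved in three steps: Section~\ref{sec:network} gives the universality theorem, Section~\ref{sec:market} uses it to embed nonlinear equations on trees into markets, and Section~\ref{sec:tree} shows that these equations are hard. Section~\ref{sec:disc} concludes with some remaining questions.

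\section{Problem definitions}\label{sec:def}
A {\sl market} consists of buyers and of divisible goods in unit supply. Buyer $i$ has a budget $m_i$, a utility $U_{ij}\ge0$ per unit of good $j$, and a utility limit $c_i>0$. Good $j$ has an earning limit $d_j>0$. Following \cite{GHM}, prices $p\ge0$ and an allocation $x\ge 0$ form a (thrifty and modest) {\sl equilibrium} if the following hold.
\begin{enumerate}[(i)]
\item The bundle $x_i$ maximizes $\min\{c_i,\sum_jU_{ij}x_{ij}\}$ among the nonnegative bundles of cost at most $m_i$. It satisfies $\sum_jU_{ij}x_{ij}\le c_i$, and contains only goods maximizing $U_{ij}/p_j$.
\item For every good $j$ we have $\sum_ix_{ij}\le\min\{1,d_j/p_j\}$, with equality if $p_j>0$.
\end{enumerate}
Thus good $j$ earns exactly $\min\{p_j,d_j\}$. A buyer who does not reach her limit spends her entire budget, and all goods she values have positive prices. We call buyer $i$ {\sl satiable} if $c_i\le\sum_jU_{ij}$.

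The market is {\sl money clearing} if, for every set of buyers, their total budget is at most the total earning limit of the goods valued by at least one of them. Such markets have equilibria \cite{GHM}. An {\sl $\varepsilon$-equilibrium} is an equilibrium of some market obtained by multiplying each $U_{ij}$ by a factor in $[1,1+\varepsilon]$. The FPTAS of \cite{GHM} finds an $\varepsilon$-equilibrium in time polynomial in the input size and $1/\varepsilon$.

\medskip

We reduce from the following problem, called \textsc{Line}. We are given an integer $T$ in binary, a string $X_0\in\{0,1\}^n$, and Boolean circuits $S$ and $V$. These map a pair $(i,X)\in\{0,\ldots,T\}\times\{0,1\}^n$ to an $n$-bit string and to a bit, respectively. The pair is {\sl accepted} if $V(i,X)=1$, and we require that $(0,X_0)$ is accepted. The task is to find one of the following:
\begin{itemize}
\item[(L1)] an accepted pair $(T,X)$;
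\item[(L2)] an accepted pair $(i,X)$ with $i<T$ such that $(i+1,S(i,X))$ is not accepted;
\item[(L3)] two different accepted pairs with the same index $i$.
\end{itemize}
This is a total version of Sink-of-Verifiable-Line \cite{BPR,CHKPRR}, and a close relative of the forward line problems in \cite{FGMS}. It can be solved in $T$ steps by iterating $S$.

\subsection{Complexity model}
All numbers are rationals written in binary. Integer data, as in \cite{GHM}, are obtained by rescaling the units of money and of utility. In the problem \textsc{Equilibrium}, we are given a money clearing market and a rational $\varepsilon\ge0$, and have to output the prices of an $\varepsilon$-equilibrium. We denote its input size by $N$. Every algorithm for exact equilibria solves this problem.

Our reduction is the following.

\begin{theorem}\label{thm:reduction}
Consider an instance of \textsc{Line} of size $s$, and integers $q\ge2$, $D\ge1$ with $q^D\ge T$. In time $2^{O(D)}(qs)^{O(1)}$ we can construct an instance of \textsc{Equilibrium} such that any of its solutions yields a solution of the \textsc{Line} instance, in time polynomial in this bound and in the length of the prices. Every buyer values at most two goods, and fewer than $12^{D+1}$ buyers are satiable.
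\end{theorem}

The {\sl randomized Exponential Time Hypothesis} (ETH) asserts that for some $c>0$, no bounded-error algorithm decides 3SAT with $k$ variables in time $O(2^{ck})$. Cryptographic primitives are assumed to be secure against circuits of polynomial size; we do not need subexponential security. The reduction has the following consequences.

\begin{theorem}\label{thm:main}
\begin{enumerate}[(a)]
\item If \textsc{Equilibrium} can be solved in polynomial time, then instances of Unique End of Potential Line of size $s$ with $m$-bit potentials can be solved in time $2^{O(\sqrt m)}s^{O(1)}$. If it can be solved in time $N^{o(\log N)}$, then instances with $s=m^{O(1)}$ can be solved in time $2^{o(m)}$.
\item Assume randomized ETH, and that indistinguishability obfuscation and one-way permutations exist. Then \textsc{Equilibrium} has no polynomial time algorithm, even a randomized one. Moreover, it has no algorithm with running time $f(\nu)N^{O(1)}$, where $\nu$ is the number of satiable buyers and $f$ is any function.
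\end{enumerate}
\end{theorem}

\section{Applications of the reduction}\label{sec:app}
We first derive Theorem~\ref{thm:main} from Theorem~\ref{thm:reduction}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
An instance of Unique End of Potential Line \cite{FGMS} consists of circuits $S_0,P_0:\{0,1\}^n\to\{0,1\}^n$ and $\pi:\{0,1\}^n\to\{0,\ldots,2^m-1\}$, with $P_0(0^n)=0^n\ne S_0(0^n)$ and $\pi(0^n)=0$. Its solutions include the following three types:
\begin{enumerate}[(1)]
\item a string $X$ with $P_0(S_0(X))\ne X$;
\item a string $X$ with $S_0(X)\neq X$, $P_0(S_0(X))=X$ and $\pi(S_0(X))\le\pi(X)$;
\item strings $X\ne Y$, neither fixed by $S_0$, with $\pi(X)=\pi(Y)$ or $\pi(X)<\pi(Y)<\pi(S_0(X))$.
\end{enumerate}
Let $T=2^m-1$, and accept $(i,X)$ if $\pi(X)\le i<\pi(S_0(X))$. Let $S(i,X)=X$ if $i+1<\pi(S_0(X))$, and $S(i,X)=S_0(X)$ otherwise. If $(0,0^n)$ is not accepted, then $0^n$ is a solution of type (1) or (2). Otherwise we have an instance of \textsc{Line}.

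It has no solution (L1), and a solution (L3) is of type (3). For a solution (L2), the string $Y=S_0(X)$ differs from $X$ and satisfies $\pi(S_0(Y))\le\pi(Y)$. If $P_0(Y)\ne X$, then $X$ is of type (1). Otherwise $Y$ is of type (1) or (2). Both statements now follow by choosing $D=\lceil\sqrt m\,\rceil$ and $q=2^D$.
\end{proof}

Part (b) adapts the obfuscated line of Bitansky, Paneth and Rosen \cite{BPR}, and uses the punctured programs of Sahai and Waters \cite{SW}. We recall the primitives. An obfuscator maps a circuit to an equivalent one in polynomial time, and the obfuscations of two equivalent circuits of equal size are indistinguishable. One-way permutations give an injective pseudorandom generator $G:\{0,1\}^q\to\{0,1\}^{2q}$ \cite{BM,GL}. They also give puncturable pseudorandom functions $f_K:\{0,1\}^q\to\{0,1\}^q$ \cite{GGM,SW}. Here a key punctured at $j$ evaluates $f_K$ everywhere except at $j$, and $f_K(j)$ is indistinguishable from uniform given this key.

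\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose there is an algorithm with running time $f(\nu)N^{O(1)}$ and success probability $2/3$. Fix a constant $D$. Consider a 3CNF formula on $k$ variables, where we may assume that $k$ is a large multiple of $D$. Let $T=2^k$ and $q=2^{k/D}$; the number $q$ also serves as the security parameter. We identify the assignments with $0,\ldots,T-1$, and may assume that $0$ is not satisfying.

Choose a random key $K$, and define a circuit $E(i,X)$ as follows. It outputs $\bot$ if $X\ne f_K(i)$ or if $i$ is a satisfying assignment. Otherwise it outputs $f_K(i+1)$ if $i<T$, and $X$ if $i=T$. Let $S$ be an obfuscation of $E$, accept the pairs on which it does not output $\bot$, and let $X_0=f_K(0)$. We solve this instance by Theorem~\ref{thm:reduction}, and answer ``unsatisfiable'' if and only if we obtain a solution (L1). The running time is $O(2^{ck/D})$, where $c$ does not depend on $D$. It remains to show that the answer is correct, as this contradicts randomized ETH for large $D$.

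If the formula is unsatisfiable, then the only solution is $(T,f_K(T))$, and we find it with probability at least $2/3$. Suppose that $i^*\ge1$ is satisfying. For $i^*\le j\le T$, let $E_j$ output $\bot$ whenever $i^*\le i\le j$, and agree with $E$ elsewhere. All circuits, including $E$, are padded to the same size $q^{O(1)}$. The circuit $E_{i^*}$ is equivalent to $E$, while $E_T$ admits no solution (L1).

In $E_{j-1}$, the value $f_K(j)$ is only used in the test $X=f_K(j)$. We pass to $E_j$ in four steps.
\begin{enumerate}[1.]
\item Puncture the key at $j$, and test $G(X)=Y$ instead, where $Y=G(f_K(j))$. The circuit stays equivalent since $G$ is injective.
\item Replace $f_K(j)$ by a uniform string.
\item Replace $Y$ by a uniform string.
\item Replace the circuit by $E_j$. The two are equivalent unless $Y$ is in the image of $G$, which has probability $2^{-q}$.
\end{enumerate}
The string $X_0$ can be computed from the punctured key, so each step changes the instance indistinguishably. There are at most $4T=4q^D$ steps in total, a polynomial in $q$. Hence we find a solution (L1) with negligible probability only.
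\end{proof}

\section{Background and overview}\label{sec:background}

\subsection{Markets with nearly equal prices}
Suppose all prices are close to a common value, and let $y_v$ be the suitably scaled deviation of the price of good $v$. A buyer who values two goods $u$ and $v$ moves her budget from $u$ to $v$ when $y_u-y_v$ passes a threshold. She therefore behaves like a capacitated arc in a minimum-cost flow problem with node potentials $y$. A good at its earning limit absorbs a fixed amount of money, which gives flow conservation. A buyer at her utility limit buys a fixed quantity, so her spending increases with the price.

Together, these make an equilibrium a critical point of $Q(y)-\frac12\sum_v\kappa_vy_v^2$, where $Q$ is the convex dual objective of a minimum-cost flow problem. Kroer, Mehta and Nan \cite{KMN} reach chores markets through a similar concave quadratic program over difference constraints. Their program has an additional global linear equation. In ours all interactions are pairwise and submodular.

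\subsection{Parametric minimum-cost flows}
Zadeh \cite{Zadeh} constructed networks whose parametric value function has exponentially many breakpoints. Disser and Skutella \cite{DS} showed that the flows along the parametric curve can encode an NP-hard problem. Their counting network is used in \cite{KMN} to approximate a parabola, and \cite{LMTYZ} encode quadratic functions by chains of maximum-minimum gadgets. Our construction also starts with a parabola, written as a sum of iterated tent maps (see e.g.\ \cite{Yarotsky}).

We need the value function itself to encode an arbitrary circuit. Simulating gates with geometrically decreasing weights is a familiar method \cite{GSS,FGHS}. The difficulty is that every gate contributes to the optimum value, with a much larger weight than the output. We arrange the gates in complementary groups whose contributions cancel exactly.

\subsection{Nested search}
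With circuits available, a market can enforce equations of the form $g_v(z_v)=\sum_{u\sim v}z_u$ on a tree. The equation at a leaf says that its variable is $g_v^{-1}$ of the variable at the parent. A tree can thus add functions and invert increasing ones. We show that a function whose evaluation needs $q^k$ steps along the line is, up to a known term and a small error, a sum of twelve increasing functions whose inverses need only $q^{k-1}$ steps. Inversion performs a search for $q$ consecutive checkpoints, stored in the digits of a real number.

The functions come in mirror pairs, so that the checkpoints cancel in the sum. Nested search is the source of recent query lower bounds for Tarski fixed points, and Liu and Wang \cite{LW} use reflected pairs for a similar cancellation. A market imposes a further restriction. Its equations are the gradient of a function that can be evaluated efficiently, and so we must be able to compute the {\sl integral} of every $g_v$. In a direct search construction, this integral depends on checkpoints that are not yet known. We avoid this by attaching every checkpoint to a function with integral zero.

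\section{Universality of parametric flows}\label{sec:network}
A {\sl network function} of the real variables $y_1,y_2,\ldots$ is the sum of an affine function and of terms
\[
w_e\,(y_u-y_v-\ell_e)^+,\qquad e=uv,
\]
with rational weights $w_e\ge0$ and rational lengths $\ell_e$. Here $y_0=0$ is allowed as one of the variables, and $t^+=\max\{t,0\}$. Network functions are convex, and minimizing one is the dual of a minimum-cost flow problem.

A {\sl representation} of a function $g$ on an interval is a network function $Q(t,y)$ with a bound $R$, such that $g(t)=\min_yQ(t,y)$ for each $t$ in the interval, and the minimum is attained with $\|y\|_\infty\le R$. Representations can be added and multiplied by positive numbers. We may also add affine functions of $t$, shift $t$, and rescale all variables by a common positive factor. The {\sl interpolation} of a function on the integers is its extension that is linear between consecutive integers.

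\begin{theorem}\label{thm:universal}
Given a Boolean circuit computing $C:\{-A,\ldots,A\}\to\Z$ and a number $K_0>0$, we can compute in polynomial time a number $K\ge K_0$ and a representation on $[-A,A]$ of the interpolation of $Kt^2+C(t)$.
\end{theorem}

It suffices to find some $K>0$, since we can then add a multiple of the representation for $C=0$. We may also assume that $C$ is defined on $\{0,\ldots,2^n\}$, where $n\ge2$, and vanishes at even numbers. Indeed, a general $C$ is the sum of integer shifts of two such functions, and a shift changes $Kt^2$ by an affine function.

We define a sequence of {\sl penalties} $\Pi_1,\ldots,\Pi_r$. At integer points they take integer values, and each is nonnegative whenever all earlier ones vanish. Until Section~\ref{sec:net-analysis}, all variables, including $t$, are integers in $[0,2^n]$.

\subsection{Folding}
Let $M_k=2^{n-k}$, $y_0^-=0$ and $y_0^+=t$. For $k=1,\ldots,n$ we introduce variables $y_k^-$ and $y_k^+$, and we write $g_k=y_k^+-y_k^-$. All further variables are called {\sl wires}. Consider the inequalities
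\begin{equation}\label{eq:fold}
y_k^-\ge\max\{y_{k-1}^-,\,y_{k-1}^+-M_k\},\qquad y_k^+\le\min\{y_{k-1}^+,\,y_{k-1}^-+M_k\},
\end{equation}
together with $y_n^-\le y_n^+$, and $y_n^-\le u\le y_n^+$ for every wire $u$. These form a system of difference constraints. Let $\Pi_1$ be the sum of their violations, and let
\[
\Pi_2=t(2^n-t)-\sum_{k=1}^nM_kg_k .
\]

\begin{claim}\label{cl:fold}
If $\Pi_1=0$ then $\Pi_2\ge0$, with equality if and only if (\ref{eq:fold}) is tight for all $k$. In that case $y_k^-+y_k^+=t$ and $g_k=M_k-|g_{k-1}-M_k|\in[0,M_k]$ for all $k\ge1$. In particular, $y_n^-=\lfloor t/2\rfloor$ and $y_n^+=\lceil t/2\rceil$.
\end{claim}
\begin{proof}
By (\ref{eq:fold}), $g_k\le M_k-|g_{k-1}-M_k|$, with equality exactly when both inequalities are tight. The function $g\mapsto g(2M_k-g)$ is symmetric about $M_k$ and strictly increasing below $M_k$. Hence
\[
g_{k-1}(M_{k-1}-g_{k-1})\ \ge\ g_k(2M_k-g_k)\ =\ M_kg_k+g_k(M_k-g_k),
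\]
with the same condition for equality. We sum over $k$, using $g_0=t$ and that $g_n\in\{0,1\}$ gives $g_n(M_n-g_n)=0$. This proves the first statement. The others follow by induction on $k$.
\end{proof}

\subsection{Wires and gates}
Assume $\Pi_1=\Pi_2=0$. If $t$ is even, all wires are equal to $t/2$. If $t$ is odd, each wire $u$ carries the bit $u-y_n^-$.

For $k=1,\ldots,n-1$, we introduce wires $u_k,\bar u_k$ and the penalty
\[
\big|u_k-(y_{k-1}^+-M_k/2)\big|+\big|\bar u_k-(y_{k-1}^-+M_k/2)\big|-(M_k-g_k-g_n).
\]
The two targets in the absolute values are the integers $t/2\pm(g_{k-1}-M_k)/2$. We have $|g_{k-1}-M_k|=M_k-g_k$, and this is at least $g_n$ by parity. Thus each target is at distance $(M_k-g_k-g_n)/2$ from the interval $[y_n^-,y_n^+]$. The penalty is therefore nonnegative, and it vanishes exactly when each wire is at the point of this interval nearest to its target. For odd $t$, this means that $u_k$ carries the truth value of $g_{k-1}>M_k$, and $\bar u_k$ carries its negation.

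These bits determine an odd $t$: we have $g_{n-1}=1$, and the $k$th bit tells whether $g_{k-1}$ equals $g_k$ or $2M_k-g_k$. Hence a polynomial size circuit of AND and NOT gates computes the binary digits of $C(t)$ from them. We represent each signal by a pair of wires with complementary bits, so a NOT gate just exchanges the two wires. We process the AND gates in topological order. For a gate with inputs $(u,\bar u)$ and $(v,\bar v)$, we add wires $o,o',\bar o$ and three penalties in the following order:
\begin{gather*}
(o-u)^++(o-v)^++(o'-u)^++(o'-\bar v)^++(\bar u-\bar o)^++(\bar v-\bar o)^+,\\
u+y_n^--o-o',\qquad\qquad o+\bar o-t .
\end{gather*}
For even $t$, all three vanish. For odd $t$, let us identify the wires with their bits. The first penalty vanishes if and only if $o\le uv$, $o'\le u(1-v)$ and $\bar o\ge1-uv$. The second equals $u-o-o'$. It is then nonnegative, and vanishes exactly when the first two inequalities are tight. The third equals $o+\bar o-1$. It is then nonnegative, and vanishes exactly when $\bar o=1-uv$. So the pair $(o,\bar o)$ represents the output of the gate.

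Finally, let $L$ be the linear combination of the terms $o-y_n^-$, over the output wires $o$, that evaluates the two's complement expansion of the output. For each integer $t$ there is exactly one integer point at which all penalties vanish, and there $L=C(t)$.

\subsection{Analysis}\label{sec:net-analysis}
\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $H\ge1$ be an integer that bounds $|L|$ and all $|\Pi_j|$ on the box with sides $[0,2^n]$. Let $\Lambda=4H$ and $Q_0=L+\sum_j\Lambda^{r+1-j}\Pi_j$. Suppose that $\Pi_j$ is the first nonzero penalty at an integer point of the box, and let $i=r+1-j\ge1$. Then $\Pi_j\ge1$, and so $Q_0\ge\Lambda^i-2H\Lambda^{i-1}\ge2H$. Thus for each integer $t$, the minimum of $Q_0$ over the integer points of the box is $C(t)$.

Let $K=\Lambda^{r-1}$ be the coefficient of $\Pi_2$. In $Q=Q_0+Kt^2$ the quadratic terms cancel, so $Q$ is a network function with integer lengths. For real $(t,y)$ in the box and $\theta$ uniform in $[0,1)$, we have
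\[
Q(t,y)=\mathbb{E}\,Q(\lfloor t+\theta\rfloor,\lfloor y+\theta\mathbf 1\rfloor).
\]
This is because every difference of two variables is rounded to one of the adjacent integers and keeps its mean. Hence the minimum of $Q(t,\cdot)$ over the box is at least the interpolation of $Kt^2+C(t)$. By convexity it is also at most this value.

To remove the box, we add for each coordinate of $y$ its distance from $[0,2^n]$, multiplied by a Lipschitz constant of $Q$ for the $\ell_1$-norm. All numbers have polynomial length.
\end{proof}

\begin{lemma}\label{lem:square}
Given rationals $\ell$ and $R,\delta>0$, we can compute in polynomial time a network function of $y_u$, $y_v$ and auxiliary variables with the following property. For $|y_u|,|y_v|\le R$, its minimum over the auxiliary variables is within $\delta$ of $(y_u-y_v-\ell)^2$, and it is attained in a box that we can compute.
\end{lemma}
\begin{proof}
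Apply Theorem~\ref{thm:universal} with $C=0$ and rescale. We get a representation, on $|t|\le 2R+|\ell|$, of the piecewise linear function with breakpoints $\mu\Z$ that agrees with $t^2$ there. Its error is at most $\mu^2/4\le\delta$ for a suitable $\mu$. Now substitute $y_u-\ell-y_v$ for $t$, and $y_i-y_v$ for each auxiliary variable $y_i$. The result is again a network function, in which $y_v$ plays the role of $y_0$.
\end{proof}

\section{From tree systems to markets}\label{sec:market}
For $C:\Z\to\Z$, let $\Delta C(a)=C(a+1)-C(a)$. A {\sl tree system} consists of a tree, a tolerance $\gamma>0$, and the following data for each node $v$: rationals $\alpha_v>0$, $0<h_v\le1$ and $R_v\ge1$, and a function $C_v:\Z\to\Z$. This function is given by a Boolean circuit on a finite interval, and is zero elsewhere.

A {\sl solution} is a vector $z$ with $|z_v|\le R_v$ that has the following property. For each node $v$, with $a=\lfloor z_v/h_v\rfloor$, there is a number $\chi_v$ in the closed interval between $\Delta C_v(a)$ and $\Delta C_v(a+1)$ such that the {\sl residual}
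\[
r_v=\alpha_vz_v-h_v\chi_v-\sum_{u\sim v}z_u
\]
satisfies
\begin{equation}\label{eq:sol}
r_v\ge-\gamma\ \text{ if }z_v\le R_v-1,\qquad\quad r_v\le\gamma\ \text{ if }z_v\ge-R_v+1 .
\end{equation}
Whether a given $z$ is a solution depends on only three values of each $C_v$.

\begin{theorem}\label{thm:tree-market}
Given a tree system, we can construct in polynomial time an instance of \textsc{Equilibrium}, any solution of which yields a solution of the system in polynomial time. Every buyer values at most two goods, and there is one satiable buyer for each node.
\end{theorem}

\subsection{Description of the market}
Let $Q$ be a network function on a box $\mathcal Y=\prod_{v=1}^n[-R_v,R_v]$ with all $R_v\ge1$, and let $\kappa\ge0$ be a rational vector. We call $y\in\mathcal Y$ {\sl $\delta$-critical} if
\begin{equation}\label{eq:critical}
Q(y')-Q(y)\ge\sum_v\kappa_vy_v(y'_v-y_v)-\delta\qquad\text{for all }y'\in\mathcal Y .
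\end{equation}

\begin{lemma}\label{lem:market}
For $0<\delta\le1$, finding a $\delta$-critical point reduces in polynomial time to \textsc{Equilibrium}. Every buyer values at most two goods, and there is one satiable buyer for each $v$ with $\kappa_v>0$.
\end{lemma}
\begin{proof}
On the box we have $\pm y_v=(\pm y_v+R_v)^+-R_v$. We may thus assume that $Q=\sum_{e=uv}w_e(y_u-y_v-\ell_e)^+$, with $w_e>0$ and $u\ne v$. Let $H\ge2$ be an integer that bounds $n$, $\sum_ew_e$, $\sum_v\kappa_v$, and all $|\ell_e|$ and $R_v$. Set
\[
\eta=\frac{\delta}{11H^3},\qquad\varepsilon=\eta^2,\qquad W=\frac{4H}{\eta},\qquad P=\frac{10H^2}{\eta^3}.
\]
The goods are $0,1,\ldots,n$. Their earning limits are $d_0=2P$ and, for $v\ge1$,
\[
d_v=W+\kappa_v/\eta+\sum_{e\text{ leaves }v}w_e .
\]
Hence $W\le d_v<2W\le P/2$. The buyers are as follows, where the last three types are present for $v\ge1$.
\begin{center}
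\begin{tabular}{llll}
buyer & budget & utilities & limit\\\hline
anchor & $P$ & $1$ for good $0$ & $10$\\
arc $e=uv$ & $w_e$ & $1+\eta\ell_e$ for $u$, and $1$ for $v$ & $10$\\
upper guard of $v$ & $W$ & $1+\eta R_v$ for $v$, and $1$ for $0$ & $10$\\
lower guard of $v$ & $W$ & $1-\eta R_v$ for $v$, and $1$ for $0$ & $10$\\
satiable buyer of $v$ (if $\kappa_v>0$) & $2\kappa_v/\eta$ & $1$ for $v$ & $\kappa_v/(\eta P)$
\end{tabular}
\end{center}
The arc buyers and the satiable buyers together own at most $3H/\eta<W$. All buyers other than the anchor together own at most $\eta^2P$. So a set of buyers containing someone who values good $0$ owns at most $d_0$, and any other set owns less than every $d_v$. The market is therefore money clearing.

Consider an $\varepsilon$-equilibrium. No buyer can reach the limit $10$. Hence the buyers with this limit spend their budgets, and all prices are positive. Good $0$ earns less than $d_0$, so $P\le p_0\le(1+\eta^2)P$. Define $\hat y_v$ by $p_v=(1+\eta\hat y_v)p_0$, and let $y_v$ be the nearest point to $\hat y_v$ in $[-R_v,R_v]$. We show that $y$ is $\delta$-critical.

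The perturbation multiplies the ratio of a buyer's two utilities by a factor in $[1-\eta^2,1+\eta^2]$. Thus each guard of $v$ buys only $v$ when $\hat y_v$ is below a threshold, and only $0$ when it is above. The threshold is within $2\eta$ of $R_v$ for the upper guard, and within $2\eta$ of $-R_v$ for the lower guard. If $\hat y_v<-R_v-2\eta$, then $v$ earns at least $2W>d_v$. If $\hat y_v>R_v+2\eta$, then $v$ earns less than $W\le\min\{p_v,d_v\}$. Both are impossible, and so $|\hat y_v-y_v|\le2\eta$. In particular $|\eta\hat y_v|\le1/4$ and $p_v\ge P/2$, so that $v$ earns exactly $d_v$.

To reach her limit, the satiable buyer of $v$ needs $(\kappa_v/\eta)(1+\eta\hat y_v)$ units of money, up to a factor in $[1-\eta^2,1+\eta^2]$. She can afford this, so her spending is within $4\kappa_v\eta$ of $\kappa_v/\eta+\kappa_vy_v$. Let $f_e$ be the money that the buyer of the arc $e=uv$ spends on $v$. Let $g_v^-$ be the money spent by the lower guard on $v$, and $g_v^+$ the money spent by the upper guard on $0$. Since $v$ earns $d_v$,
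\begin{equation}\label{eq:balance}
\Big|\sum_{e\text{ leaves }v}f_e-\sum_{e\text{ enters }v}f_e-\kappa_vy_v-(g_v^--g_v^+)\Big|\le4\kappa_v\eta .
\end{equation}
If $g_v^->0$ then $y_v\le-R_v+2\eta$, and if $g_v^+>0$ then $y_v\ge R_v-2\eta$. So at most one of the two is positive, and by (\ref{eq:balance}) it is at most $2H^2$. Consequently,
\begin{equation}\label{eq:guard}
(g_v^--g_v^+)(y_v'-y_v)\ge-4H^2\eta\qquad\text{for all }y'\in\mathcal Y .
\end{equation}

For an arc $e=uv$, let $t_e=y_u-y_v-\ell_e$, and define $t'_e$ from $y'$ in the same way. If $f_e>0$, then $1+\eta\hat y_u\ge(1+\eta\ell_e)(1+\eta\hat y_v)-2\eta^2$. This gives $t_e\ge-(H(H+1)+6)\eta\ge-3H^2\eta$. Similarly, $f_e<w_e$ implies $t_e\le3H^2\eta$. It follows that $w_et_e^+\le f_et_e+3H^2\eta w_e$. We also have $w_e(t'_e)^+\ge f_et'_e$. Using (\ref{eq:balance}) and (\ref{eq:guard}),
\[
Q(y')-Q(y)\ge\sum_ef_e(t'_e-t_e)-3H^3\eta\ge\sum_v\kappa_vy_v(y'_v-y_v)-(3H^3+4H^3+8H^2)\eta .
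\]
The error term is at most $11H^3\eta=\delta$.
\end{proof}

\subsection{Smoothing}
The derivative of the function in Theorem~\ref{thm:universal} has jumps of order $K$, much larger than the values of $C$. We remove them by adding two smoothed copies, shifted by half a period.

Let $C:\Z\to\Z$ have finite support, let $0<h\le1$, and let $K>0$ satisfy $K\ge4\max|C|$. Let $\Gamma$ be the interpolation of $Kt^2/2-C(t)$, and define
\begin{equation}\label{eq:G}
G(z)=\min_{\tau,\tau'}\Big\{\frac{h^2}2\Gamma\Big(\frac{2\tau}h\Big)+K(z-\tau)^2+\frac{h^2}2\Gamma\Big(\frac{2\tau'}h\Big)+K\Big(z+\frac h2-\tau'\Big)^2\Big\}-\frac{Khz}2 .
\end{equation}

\begin{lemma}\label{lem:smooth}
The minimum in (\ref{eq:G}) is attained with $|\tau|,|\tau'|\le|z|+1$. The function $G$ has a $4K$-Lipschitz derivative. Moreover, $G'(z)=2Kz-h\chi$ for some $\chi$ between $\Delta C(a)$ and $\Delta C(a+1)$, where $a=\lfloor z/h\rfloor$.
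\end{lemma}
\begin{proof}
The slope of $\Gamma$ on $[a,a+1]$ is $s_a=K(a+\frac12)-\Delta C(a)$. It lies in $[Ka,K(a+1)]$, so $\Gamma$ is convex. Consider the Moreau envelope $E(x)=\min_t\{\Gamma(t)+\frac K2(x-t)^2\}$. Its minimizer $t$ is characterized by $K(x-t)\in\partial\Gamma(t)$, and $E'(x)=K(x-t)$. For $x\in[2a,2a+2]$, this condition holds for some $t\in[a,a+1]$, and gives
\[
E'(x)=\begin{cases}\min\{K(x-a),\,s_a\}&\text{if }2a\le x\le2a+1,\\ \max\{s_a,\,K(x-a-1)\}&\text{if }2a+1\le x\le2a+2.\end{cases}
\]
Substituting $x=2z/h$ and $t=2\tau/h$, we get $G(z)=\frac{h^2}2(E(x)+E(x+1))-Khz/2$. The bounds on $\tau,\tau'$ and the Lipschitz constant follow, and
\[
G'(z)=h\big(E'(x)+E'(x+1)-K/2\big).
\]
If $2a\le x\le2a+1$, then $E'(x)$ and $E'(x+1)$ are the minimum and the maximum of the same two numbers. Their sum is $K(x+\frac12)-\Delta C(a)$. If $2a+1\le x\le2a+2$, let $\xi=K(x-2a-\frac32)$. Then
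\[
E'(x)+E'(x+1)=K(x+\tfrac12)+\big[\max\{-\Delta C(a),\xi\}+\min\{\xi,-\Delta C(a+1)\}-\xi\big].
\]
For every $\xi$, the expression in brackets lies between $-\Delta C(a)$ and $-\Delta C(a+1)$.
\end{proof}

\subsection{Analysis}
\begin{proof}[Proof of Theorem~\ref{thm:tree-market}]
For each node $v$, Theorem~\ref{thm:universal} gives a number $K_v\ge4\max|C_v|$ and a representation of the interpolation $\Gamma_v$ of $K_vt^2/2-C_v(t)$ on $|t|\le2(R_v+1)/h_v$. Define $G_v$ by (\ref{eq:G}), and let
\[
\Phi(z)=\sum_v\Big(G_v(z_v)+\frac{\alpha_v}2z_v^2\Big)+\frac12\sum_{\text{edges }uv}(z_u-z_v)^2,\qquad\kappa_v=2K_v+\deg(v).
\]
By Lemma~\ref{lem:smooth}, $\partial_v\Phi(z)-\kappa_vz_v$ equals the residual $r_v$ for an admissible choice of $\chi_v$. Let $\Lambda\ge1$ be a Lipschitz constant of every $\partial_v\Phi$ as a function of $z_v$. We may assume $\gamma\le1$. Put $\theta=\gamma/\Lambda$ and $\delta=\gamma\theta/6$.

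We keep $\tau_v,\tau_v'\in[-R_v-1,R_v+1]$ as variables, replace each occurrence of $\Gamma_v$ by its rescaled representation, and approximate each square by Lemma~\ref{lem:square}. This gives a network function $Q(z,y)$ on a box such that $|\min_yQ(z,y)-\Phi(z)|\le\delta$ whenever $|z_v|\le R_v$ for all $v$. We set $\kappa=0$ on the variables $y$, and apply Lemma~\ref{lem:market}.

Let $(z,y)$ be $\delta$-critical. Minimizing over the auxiliary variables in (\ref{eq:critical}), we obtain
\[
\Phi(z')-\Phi(z)\ge\sum_v\kappa_vz_v(z'_v-z_v)-3\delta
\]
for all $z'$ in the box. If $z_v\le R_v-1$, we may obtain $z'$ by increasing $z_v$ by $\theta$. This gives $\theta r_v+\Lambda\theta^2/2\ge-3\delta$, that is, $r_v\ge-\gamma$. The other half of (\ref{eq:sol}) is symmetric.
\end{proof}

\section{From lines to tree systems}\label{sec:tree}

\subsection{Profiles}
Let us fix $T$, $n$, $X_0$, $q$ and $D$. We encode the pairs $(i,X)$ by integers in $[0,2^b)$, where $b=n+\lceil\log_2(T+1)\rceil$, and call these integers {\sl states}. A {\sl line} is any sequence $(X_0,\ldots,X_T)$ of $n$-bit strings that starts with the given $X_0$. The circuits $S$ and $V$ will not be used until Section~\ref{sec:finish}.

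A line defines two kinds of oracle gates. A {\sl membership gate} tests whether a state is one of the pairs $(i,X_i)$. The gate $\jump_k$ maps $(i,X_i)$ to $(i',X_{i'})$ for $i'=\min\{T,i+q^k\}$, and fixes all other states. Thus $\jump_k$ is the $q$-fold iterate of $\jump_{k-1}$. An equation $\sigma'=\jump_k(\sigma)$ can be checked using membership gates only. A {\sl $k$-circuit} is a Boolean circuit with any number of membership gates and one $\jump_k$ gate.

A {\sl profile} with integer bound $B\ge2$ assigns to every line a differentiable function $F:\R\to\R$ that vanishes outside $[-B,B]$ and has a $B$-Lipschitz derivative. Its {\sl mesh} and its {\sl table} are
\[
h=\frac1{4B^2},\qquad C(a)=\big\lfloor F(ah)/h^2\big\rfloor\quad(a\in\Z).
\]
We have $C(a)=0$ for $|a|\ge4B^3$. Since $|F|\le B^3/2$, we also have $|C(a)|\le8B^7$. We speak of a {\sl $k$-profile} if a single $k$-circuit computes the table for all lines, and of a {\sl plain profile} if a circuit without oracle gates does.

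\begin{claim}\label{cl:table}
If $|a-x/h|\le2$, then $|h\,\Delta C(a)-F'(x)|\le1/B$.
\end{claim}
\begin{proof}
By the mean value theorem, $h\,\Delta C(a)$ is within $h$ of $F'(\xi)$ for some $\xi$ with $|\xi-x|\le3h$. The total error is at most $h+3Bh\le1/B$.
\end{proof}

\subsection{Splitting a profile}
\begin{lemma}\label{lem:split}
Let $F$ be a $k$-profile with bound $B$, where $k\ge1$. We can construct an integer $B'\ge4B$, a rational $\lambda\in[1/B',1]$, a plain profile $F_0$ and $(k-1)$-profiles $F_1,\ldots,F_{12}$, all with bound $B'$, such that the following hold for every line.
\begin{enumerate}[(i)]
\item For $i\ge1$, the map $z\mapsto\lambda z-F_i'(z)$ is an increasing bijection of $\R$. Its inverse $Z_i$ has Lipschitz constant at most $B'/(64B)$.
\item For all $x\in\R$,
\[
\Big|\sum_{i=1}^{12}Z_i(x)-\frac{12x}\lambda+F_0'(x)-F'(x)\Big|\le\frac1B .
\]
\end{enumerate}
We have $\log B'=8\log B+O(q(b+\log q))$. Each new circuit consists of at most two copies of the old one, with the $\jump_k$ gate removed, and $(\log B')^{O(1)}$ further gates. The construction takes time polynomial in these sizes.
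\end{lemma}
\begin{proof}
Let $h$ and $C$ be the mesh and the table of $F$. For $|a|\le4B^3$, let $\sigma_0(a)$ be the state that enters the $\jump_k$ gate when $C(a)$ is computed. The {\sl checkpoints} are $\sigma_j(a)=\jump_{k-1}(\sigma_{j-1}(a))$ for $j=1,\ldots,q$. Using membership gates only, we can compute $\sigma_0(a)$ from $a$, and $C(a)$ from $a$ and $\sigma_q(a)$.

Let $M=64q2^b$, and for $j=0,\ldots,q$ let
\[
t_j=3-j/q,\qquad\rho_j=8B^7M^{q-j}.
\]
We set $\lambda=3/\rho_0$ and $B'=128q\rho_0B$. We use the following continuous piecewise linear functions on $[-3,3]$.
\begin{itemize}
\item $\Theta$ is odd, has breakpoints $\pm t_j$, and satisfies $\Theta(t_j)=\rho_j$.
\item $\varphi$ has integer breakpoints. It satisfies $\varphi(-1)=\frac12$ and $\varphi(1)=-\frac12$, and vanishes at all other integers. We extend it by zero to $\R$.
\item For $j\ge1$, $\beta_j$ is even, equals $1$ on $[0,t_j]$, and equals $0$ on $[t_{j-1},3]$. It has one further breakpoint at the middle of $[t_j,t_{j-1}]$, with value $-2qt_j-\frac12$.
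\end{itemize}
The last value is chosen so that $\int\beta_j=0$. Also, $|\beta_j'|\le12q^2$. For a sign $\epsilon\in\{+1,-1\}$, let
\begin{equation}\label{eq:Y}
Y_{a,\epsilon}(t)=\Theta(t)+\epsilon\sum_{j=1}^q3\rho_j\sigma_j(a)\beta_j(t)+\frac12C(a)\varphi(t).
\end{equation}

\begin{claim}\label{cl:slope}
All slopes of $Y_{a,\epsilon}$ lie in $[1,2q\rho_0]$. This remains true if some of the coefficients $\sigma_j(a)$ and $C(a)$ are replaced by zero.
\end{claim}
\begin{proof}
On $[-2,2]$ every $\beta_j$ is constant, $\Theta$ has slope $4B^7$, and the last term has slope at most $2B^7$ in absolute value. For $t_j\le|t|\le t_{j-1}$, only $\Theta$ and $\beta_j$ vary. Here $\Theta$ has slope $q(M-1)\rho_j$, and the term with $\beta_j$ has slope at most $36q^22^b\rho_j=\frac9{16}qM\rho_j$ in absolute value. Both bounds follow, since $M\rho_j\le\rho_0$.
\end{proof}

The twelve functions are indexed by a residue $r$ modulo $6$ and a sign $\epsilon$. For $a\equiv r\pmod6$ with $|a|\le4B^3$, we call $[h(a-3),h(a+3)]$ a {\sl window}, and on it we define
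\[
Z_{r,\epsilon}\big(h(a+t)\big)=h\big(a/\lambda+Y_{a,\epsilon}(t)\big),\qquad-3\le t\le3 .
\]
Outside these windows, let $Z_{r,\epsilon}(x)=x/\lambda$. Since $Y_{a,\epsilon}(\pm3)=\pm3/\lambda$, the function $Z=Z_{r,\epsilon}$ is continuous. By Claim~\ref{cl:slope}, it is an increasing bijection with slopes between $1$ and $2q\rho_0=B'/(64B)$. The integral of $Z(x)-x/\lambda$ over each window is zero, because $\Theta$ and $\varphi$ are odd and $\int\beta_j=0$. Define
\begin{equation}\label{eq:child}
F_{r,\epsilon}(z)=\frac\lambda2\Big(z-\frac x\lambda\Big)^2+\int_{-\infty}^x\Big(Z(\xi)-\frac\xi\lambda\Big)\,d\xi,\qquad\text{where }x=Z^{-1}(z).
\end{equation}
Differentiating gives $F_{r,\epsilon}'(z)=\lambda z-Z^{-1}(z)$, which is $1$-Lipschitz. The windows lie in $[-2B,2B]$, so $F_{r,\epsilon}$ vanishes outside $[-2B/\lambda,2B/\lambda]$. Thus $F_{r,\epsilon}$ is a profile with bound $B'$, and (i) holds.

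Let $Z_r^\circ$ be defined like $Z_{r,\epsilon}$, with $\Theta$ in place of $Y_{a,\epsilon}$. Let
\[
F_0(x)=-2\sum_r\int_{-\infty}^x\big(Z_r^\circ(\xi)-\xi/\lambda\big)\,d\xi .
\]
This function does not depend on the line, vanishes outside $[-2B,2B]$, and has a $24q\rho_0$-Lipschitz derivative. It can be evaluated from the six windows containing $x$, so it is a plain profile with bound $B'$. The checkpoints cancel between the two signs, and therefore
\[
\sum_{r,\epsilon}Z_{r,\epsilon}(x)-\frac{12x}\lambda+F_0'(x)=h\sum_{a\in\Z}C(a)\,\varphi(x/h-a).
\]
At $x=ah$, the right-hand side equals $h(\Delta C(a-1)+\Delta C(a))/2$, and it is linear between these points. For every $x$ it is thus a convex combination of values $h\,\Delta C(a)$ with $|a-x/h|\le2$. Claim~\ref{cl:table} now gives (ii).

It remains to evaluate (\ref{eq:child}) at a rational point $z$ with one $\jump_{k-1}$ gate. The images of the windows do not depend on the line. If $z$ is in none of them, the value is zero. Otherwise we know the index $a$ of the window and the number $y=z/h-a/\lambda$. We have $y=Y_{a,\epsilon}(t)$ for an unknown $t$, and it suffices to find $t$ and $\int_{-3}^tY_{a,\epsilon}$.

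Let $N_j=\sum_{i=1}^j3\rho_i\sigma_i(a)$. By (\ref{eq:Y}), $Y_{a,\epsilon}(\pm t_j)=\epsilon N_j\pm\rho_j$. By monotonicity,
\begin{equation}\label{eq:nested}
|t|\le t_j\quad\text{implies}\quad|\epsilon y-N_j|\le\rho_j .
\end{equation}
We compute $\sigma_0(a)$ and proceed through $j=1,\ldots,q$. In step $j$ we already know $\sigma_0(a),\ldots,\sigma_{j-1}(a)$. We round $(\epsilon y-N_{j-1})/(3\rho_j)$ to the nearest integer, and test with membership gates whether the result is $\jump_{k-1}(\sigma_{j-1}(a))$. If all $q$ tests succeed, we know all checkpoints, and hence $C(a)$ and the entire function $Y_{a,\epsilon}$.

Suppose the test fails in step $j$. Then $|t|>t_j$ by (\ref{eq:nested}). We use the jump gate to obtain $\sigma_j(a)$, and stop. The terms of (\ref{eq:Y}) that are still unknown vanish outside $[-t_j,t_j]$ and have integral zero. Deleting them changes neither the value at $t$ nor the integral up to $t$. By Claim~\ref{cl:slope}, the remaining function is strictly increasing, so it determines $t$.

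In both cases we have to invert and integrate a known piecewise linear function with $O(q)$ pieces. At the points needed for the new table, this takes $(\log B')^{O(1)}$ bit operations in exact rational arithmetic.
\end{proof}

\subsection{Description of the tree system}
Let $\sigma^*=\jump_D(0,X_0)$. Since $q^D\ge T$, this is the state $(T,X_T)$. Let $\beta$ be the piecewise linear function through the points $(-1,0)$, $(0,1)$, $(1,1)$, $(3,-1)$, $(4,-1)$, $(5,0)$, extended by zero. It is $1$-Lipschitz and has integral zero. Hence
\[
F(z)=\sigma^*\int_{-\infty}^z\beta(\xi/2^{b+2})\,d\xi
\]
is a $D$-profile with bound $2^{b+5}$. The function $z-F'(z)$ has slopes at least $3/4$, and vanishes at $\sigma^*$.

We build a rooted tree of depth $D$, in which every node $v$ carries a profile $F_v$, its bound $B_v$, and a number $\lambda_v\in[1/B_v,1]$. The root carries the profile above, with $\lambda_v=1$. To a node at depth less than $D$ we apply Lemma~\ref{lem:split}. Its twelve children carry $F_1,\ldots,F_{12}$, with the numbers $B'$ and $\lambda$ of the lemma. For every node, $\psi_v(z)=\lambda_vz-F_v'(z)$ is an increasing bijection. We denote its inverse by $Z_v$.

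The data of the tree system are as follows.
\begin{itemize}
\item At a leaf, $\alpha_v=\lambda_v$, and $h_v,C_v$ are the mesh and the table of $F_v$.
\item At an inner node, $\alpha_v=\lambda_v+12/\lambda$, and $h_v,C_v$ are the mesh and the table of $F_0$. Here $\lambda$ and $F_0$ come from splitting $F_v$.
\item $R_v=B_vR_{p(v)}+1$, where $p(v)$ is the parent of $v$. For the root we use the conventions $R_{p(v)}=1$ and $z_{p(v)}=0$.
\item The tolerance is $\gamma=1/\max_vB_v$.
\end{itemize}
The line enters only through the oracle gates in the $0$-circuits at the leaves.

\subsection{Analysis}\label{sec:finish}
\begin{lemma}\label{lem:root}
For every line and every solution $z$ of its tree system, the value at the root is at distance less than $1/2$ from $\sigma^*$.
\end{lemma}
\begin{proof}
We prove by induction from the leaves that
\begin{equation}\label{eq:induction}
|\psi_v(z_v)-z_{p(v)}|\le3/B_v .
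\end{equation}
At the root, this gives a distance of at most $4/2^{b+5}<1/2$.

We first show that the residual $r_v$ is within $2/B_v$ of $\psi_v(z_v)-z_{p(v)}$. At a leaf this follows from Claim~\ref{cl:table}. At an inner node, (\ref{eq:induction}) and Lemma~\ref{lem:split}(i) give $|z_u-Z_u(z_v)|\le3/(64B_v)$ for every child $u$. By Claim~\ref{cl:table}, $|h_v\chi_v-F_0'(z_v)|\le1/(4B_v)$. Together with Lemma~\ref{lem:split}(ii), the total error is at most $(\frac{36}{64}+\frac14+1)/B_v\le2/B_v$.

Next, $|Z_v(z_{p(v)})|\le R_v-1$. Indeed, $F_v'$ vanishes outside $[-B_v,B_v]$, so $Z_v(x)$ either lies in this interval or equals $x/\lambda_v$.

Suppose now that $\psi_v(z_v)-z_{p(v)}<-3/B_v$. Then $z_v<Z_v(z_{p(v)})\le R_v-1$ and $r_v<-1/B_v\le-\gamma$, contradicting (\ref{eq:sol}). The other direction is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
In the circuits at the leaves, we replace each membership gate by $V$, rejecting indices larger than $T$. We replace $\jump_0$ by the map that sends an accepted pair $(i,X)$ with $i<T$ to $(i+1,S(i,X))$, and fixes all other states. This gives a tree system with ordinary circuits, and we apply Theorem~\ref{thm:tree-market} to it.

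The tree has fewer than $12^{D+1}$ nodes. By Lemma~\ref{lem:split}, all numbers have $2^{O(D)}q(b+\log q)$ bits, and all circuits have size $2^{O(D)}(qs)^{O(1)}$. This proves the bounds on the running time and on the buyers.

From the prices we obtain a solution $z$. We evaluate the circuit of each leaf at the three arguments that occur in the definition of a solution. Let $\mathcal S$ consist of $(0,X_0)$ and all states that enter a replaced gate or leave a replaced jump gate in these evaluations. Then $|\mathcal S|\le2^{O(D)}(qs)^{O(1)}$. We may assume $2^n\ge|\mathcal S|+2$. To ensure this, we first append to the strings a sufficiently large multiple of $D+\lceil\log_2(qs)\rceil$ bits, which $V$ requires to be zero.

We claim that $\mathcal S$ contains a solution (L1), (L2) or (L3), which we can then find by inspection. Suppose it does not. Then for each $i$, the set $\mathcal S$ contains at most one accepted pair $(i,X)$. If there is one, let $X_i=X$. Otherwise choose any $X_i$ with $(i,X_i)\notin\mathcal S$.

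The membership gate of this line agrees with $V$ on $\mathcal S$. Its gate $\jump_0$ also agrees with the replacement in all our evaluations. Indeed, an accepted input has index $i<T$. Its output is accepted and belongs to $\mathcal S$, and so it equals $(i+1,X_{i+1})$. Both maps fix the inputs that are not accepted. Hence $z$ is a solution of the tree system of this line.

By Lemma~\ref{lem:root}, $z$ determines $X_T$. However, $\mathcal S$ contains no accepted pair with index $T$, so there were at least two choices for $X_T$. This contradiction completes the proof.
\end{proof}

\section{Discussion}\label{sec:disc}
We have shown that earning limits and utility limits, each tractable on its own, together make the linear Fisher market intractable under the assumptions of Theorem~\ref{thm:main}. The reduction is not polynomial, and it does not show that the problem is $\mathsf{CLS}$-complete. The lower bounds it gives are at most of order $N^{\Omega(\log N)}$. We do not expect tree systems to give more than quasipolynomial hardness, since their interactions are monotone and Tarski fixed points can be found in quasipolynomial time \cite{TarskiQP}.

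Our markets use utility ratios that are exponentially close to one. In view of the FPTAS of \cite{GHM}, hardness requires high precision. They also use budgets and earning limits of very different sizes, and we do not know whether this is necessary. It would be interesting to settle the case in which all budgets and earning limits are equal, as in the relaxations used for Nash social welfare.

Theorem~\ref{thm:universal} does not refer to markets. It may be useful for other problems that combine a minimum-cost flow structure with a few concave terms.

\end{document}
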